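\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Real $\vee$-systems and their classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify real $\vee$-systems, the finite collections of real covectors which determine logarithmic solutions of the WDVV equations. We show that an irreducible real $\vee$-system of rank at least three either has a crystallographic hyperplane arrangement or is one of the systems $H_3$, $H_4$, $(H_4,A_1)$.

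The resulting list consists of the known systems and one further family in dimension four. The corresponding arrangements are exactly the restrictions of Coxeter arrangements, which proves the freeness conjecture of Feigin and Veselov in the real case.
\end{abstract}
\maketitle

\section{Introduction}

The generalized Witten--Dijkgraaf--Verlinde--Verlinde (WDVV) equations for a function $F$ on an $N$-dimensional vector space $V$ are
\begin{equation}\label{WDVV}
F_iB^{-1}F_j=F_jB^{-1}F_i,\qquad i,j=1,\dots,N,
\end{equation}
where $(F_i)_{kl}=\partial_i\partial_k\partial_lF$ and $B$ is a non-degenerate linear combination of the matrices $F_i$. Solutions of the form
\begin{equation}\label{Flog}
F=\sum_{\alpha\in\A}\alpha(x)^2\log\alpha(x),\qquad \A\subset V^*,
\end{equation}
arise in Seiberg--Witten theory \cite{MMM} and as almost dual prepotentials of Frobenius manifolds \cite{Du}. In 1999 Veselov found the geometric conditions on a finite set $\A$ of real covectors under which \eqref{Flog} solves \eqref{WDVV}, and he called such sets $\vee$-systems \cite{Ve}. They also underlie the trigonometric theory. Indeed, Alkadhem and Feigin showed that an irreducible Euclidean trigonometric $\vee$-system determines a rational Euclidean one, which is complex in general \cite{AF}.

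Every two-dimensional configuration is a $\vee$-system. In higher dimensions the examples include Coxeter root systems \cite{MG,Ve}, multi-parameter deformations of the classical root systems \cite{CV}, restrictions of Coxeter systems to intersections of mirrors \cite{FV07}, and families related to Lie superalgebras \cite{FV08}. Feigin and Veselov singled out the classification of $\vee$-systems as the main open problem of the theory \cite{FV08}. Later they conjectured that the hyperplane arrangement of any $\vee$-system is hereditarily free \cite{FV18}.

Earlier work on the classification concentrated on dimension three, where the known systems were catalogued by Schreiber and Veselov \cite{SV}. The list was checked to be complete for at most 10 covectors in \cite{LST}. Recently de Borbon, Panov and Veselov proved that the arrangement of a real $\vee$-system is simplicial, and that the $\vee$-systems on a given arrangement are described by linear equations and inequalities \cite{BPV}. They solved these for all known simplicial line arrangements, and so established completeness of the list for at most 27 covectors. The classification of simplicial line arrangements is itself open, and to our knowledge no bound on the size of a three-dimensional $\vee$-system was known.

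In this paper we classify real $\vee$-systems in all dimensions (Theorem \ref{main}). The main step is Theorem \ref{cryst}: apart from $H_3$, $H_4$ and the restriction $(H_4,A_1)$, an irreducible real $\vee$-system of rank $N\ge3$ has a crystallographic arrangement in the sense of Cuntz \cite{Cu}. The final list contains a one-parameter deformation of the system $(E_6,A_2)$ which we have not found in the literature. As corollaries we obtain the freeness conjecture for real $\vee$-systems and the classification of real polyhedral K\"ahler arrangements.

The proof uses the pencil of flat connections $d-t\Omega$ attached to a $\vee$-system. After the preliminary Section \ref{s.pre} we show in Section \ref{s.rigid} that the arrangement is infinitesimally rigid. For rational weights this forces the monodromy to be periodic in $t$. The configuration of vectors is seen at $t=0$, so by periodicity it can be computed in the limit $t\to+\infty$. We find this limit by the WKB method in Sections \ref{s.trees} and \ref{s.wall}. The coefficients relating the normals of adjacent chambers turn out to be sums of Stokes multipliers $2\cos(\pi/k)$. In Section \ref{s.cryst} we show that they can be made integral except in the three cases above.

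Pencils with periodic monodromy and their shift operators were studied by Etingof and Varchenko \cite{EV}. The relation between WKB asymptotics and triangulations is familiar from \cite{GMN}. The sums of cosines which we meet are the quiddities of the friezes of Conway--Coxeter and Holm--J\o rgensen \cite{CC,HJ}.

The proof of Theorem \ref{cryst} uses no computer calculations. The explicit list in Section \ref{s.list} relies in addition on the computer-assisted classification of crystallographic arrangements by Cuntz and Heckenberger \cite{CH12,CH15} and on the three-dimensional computations of \cite{BPV,SV}. Positivity is used throughout, and the classification of complex $\vee$-systems remains open.

\section{Real $\vee$-systems and their chambers}\label{s.pre}

Let $V\cong\R^N$ be a Euclidean space and let $\A\subset V$ be a finite spanning set of pairwise non-collinear non-zero vectors. For $\alpha\in\A$ put
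$$
a_\alpha=(\alpha,\alpha),\qquad n_\alpha=\alpha/|\alpha|,\qquad P_\alpha=n_\alpha n_\alpha^{T},\qquad \Pi_\alpha=\alpha^\perp .
$$
We call $a_\alpha$ the \emph{weight} of the hyperplane $\Pi_\alpha$. A \emph{flat} is an intersection of some of these hyperplanes. For a flat $X$ let $P_X$ be the orthogonal projection onto $X^\perp$, let $\A_X=\A\cap X^\perp$ be the corresponding \emph{subsystem}, and put $M_X=\sum_{\alpha\in\A_X}a_\alpha P_\alpha$. The letter $p$ always denotes a flat of codimension two. It is \emph{double} if $|\A_p|=2$ and \emph{multiple} if $|\A_p|\ge3$.

\begin{definition}
The set $\A$ is a (real) $\vee$-system if the two vectors of $\A_p$ are orthogonal for every double flat $p$, and $M_p=\kappa_pP_p$ with $\kappa_p\in\R$ for every multiple flat $p$.
\end{definition}

A system is \emph{irreducible} if it is not a union of two non-empty orthogonal subsets. Two systems are \emph{equivalent} if they differ by an orthogonal map, a common factor and signs of the vectors. For irreducible systems this is Veselov's notion, written in terms of the canonical form $\sum\alpha\otimes\alpha$ (see \cite[Section 2]{BPV}).

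\begin{lemma}\label{kappa}
Let $\A$ be an irreducible $\vee$-system. Then $\sum a_\alpha P_\alpha=\kappa I$ for some $\kappa>0$. For any proper irreducible subsystem we have $M_X=\kappa_XP_X$ with $\kappa_X<\kappa$.
\end{lemma}
\begin{proof}
We have $[P_\alpha,M_p]=0$ for $\alpha\in\A_p$. Summation over the flats $p$ with $X\subset p\subset\Pi_\alpha$ shows that every $\alpha\in\A_X$ is an eigenvector of $M_X$. Hence $M_X$ is scalar on $X^\perp$ when $\A_X$ is irreducible. Clearly $\kappa_X\le\kappa$, and equality would make $\A\setminus\A_X$ orthogonal to $\A_X$.
\end{proof}

Fix $\alpha\in\A$. For $p\subset\Pi_\alpha$ put $\bar a_p=\kappa_p$ if $p$ is multiple and $\bar a_p=a_\beta$ if $\A_p=\{\alpha,\beta\}$. By evaluating the quadratic form of $\sum a_\beta P_\beta$ on $n_\alpha$ and on $v\in\Pi_\alpha$ we get
\begin{equation}\label{sums}
a_\alpha+\sum_{p\subset\Pi_\alpha\ \text{multiple}}(\kappa_p-a_\alpha)=\kappa,\qquad
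\sum_{p\subset\Pi_\alpha}\bar a_p|P_pv|^2=\kappa|v|^2 .
\end{equation}

The \emph{restriction} of $\A$ to a flat $X$ consists of the non-zero orthogonal projections of the vectors of $\A$ to $X$, where collinear vectors are merged by adding their weights. It has the same constant $\kappa$, and for $X=\Pi_\alpha$ its weights are the numbers $\bar a_p$. We write $(R,L)$ for the restriction of a Coxeter system $R$ along a subsystem $L$. We will use the following known facts.

\begin{proposition}\label{known}
\textup{(1)} Subsystems and restrictions of a $\vee$-system are $\vee$-systems \cite[Theorems 2, 4]{FV08}.

\textup{(2)} The chambers of the arrangement of a $\vee$-system are simplicial cones \cite[Theorem 1.6]{BPV}.

\textup{(3)} Consider the irreducible $\vee$-systems with $\kappa=1$ whose arrangement is linearly isomorphic to a given one. They are determined up to equivalence by their weights, and the possible collections of weights form the relative interior of a rational polytope \cite[Theorem 1.5]{BPV}.
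\end{proposition}

Let $K$ be a chamber with walls $\Pi_1,\dots,\Pi_N$, inward unit normals $n_i$ and weights $a_i$. If the hyperplanes through a multiple flat have angular coordinates $\theta_\alpha$, then $\sum a_\alpha e^{2i\theta_\alpha}=0$, so consecutive hyperplanes form acute angles. Thus for $i\neq j$ we have $(n_i,n_j)\le0$, with strict inequality exactly when $\Pi_i\cap\Pi_j$ is multiple. In this case we join $i$ and $j$ by an edge, and we call the resulting graph the \emph{diagram} of $K$.

Let $K'$ be the chamber obtained from $K$ by crossing $\Pi_i$. We number its walls so that $\Pi_j'\cap\Pi_i=\Pi_j\cap\Pi_i$. Then
\begin{equation}\label{normals}
n_i'=-n_i,\qquad n_j'=\lambda_jn_j+\mu_jn_i\quad(j\ne i),
\end{equation}
where $\lambda_j>0$, while $\mu_j>0$ if $i$ and $j$ are joined and $\mu_j=0$ otherwise. It follows that the diagram is connected if and only if $\A$ is irreducible. Any set of walls of $K$ bounds a chamber of the subsystem which their normals span.

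The arrangement is \emph{crystallographic} if there is a lattice in $V$ such that every chamber has inward normals which form a basis of this lattice. This is the notion of \cite{Cu}, the roots being the primitive lattice vectors normal to the hyperplanes.

From now on $\A$ is an irreducible $\vee$-system of rank $N\ge3$.

\section{Rigidity and periodicity of the monodromy}\label{s.rigid}

A collection of vectors $v_\alpha\in\Pi_\alpha$, $\alpha\in\A$, is called \emph{admissible} if for every multiple flat $p$ there is a linear map $D_p\colon p^\perp\to p$ such that $(I-P_p)v_\alpha=D_pn_\alpha$ for all $\alpha\in\A_p$. This means that the vectors $n_\alpha+\epsilon v_\alpha$, $\alpha\in\A_p$, stay in a plane to first order in $\epsilon$. We put $S=\sum a_\alpha v_\alpha n_\alpha^T$. Identity \eqref{squares} below is an infinitesimal counterpart of the inequality for the Hirzebruch quadratic form in \cite{BP,BPV}.

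\begin{proposition}\label{rigid}
An admissible collection with $S=0$ is zero. Every admissible collection has the form $v_\alpha=(I-P_\alpha)Yn_\alpha$ for some $Y\in\operatorname{End}V$.
\end{proposition}
\begin{proof}
For $p\subset\Pi_\alpha$ write $P_pv_\alpha=\phi_{\alpha,p}e_{\alpha,p}$, where $e_{\alpha,p}$ is a unit vector in $\Pi_\alpha\cap p^\perp$. Let $S_p=\sum_{\alpha\in\A_p}a_\alpha v_\alpha n_\alpha^T$, and let $r_\alpha$ be the number of multiple flats in $\Pi_\alpha$. The normals at a double flat are orthogonal, so for the Hilbert--Schmidt norm we have
$$
|S|^2=\sum_{p\ \text{multiple}}|S_p|^2-\sum_\alpha(r_\alpha-1)a_\alpha^2|v_\alpha|^2 .
$$
Since $(I-P_p)S_p=D_pM_p$ and $M_p^2=\kappa_pM_p$, we also have
$$
|S_p|^2=|P_pS_p|^2+\kappa_p\sum_{\alpha\in\A_p}a_\alpha\big(|v_\alpha|^2-\phi_{\alpha,p}^2\big).
$$
Together with \eqref{sums} this gives
\begin{equation}\label{squares}
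|S|^2=\sum_{p\ \text{multiple}}|P_pS_p|^2+\sum_{p\colon\A_p=\{\alpha,\beta\}}a_\alpha a_\beta\big(\phi_{\alpha,p}^2+\phi_{\beta,p}^2\big).
\end{equation}
Let $S=0$. Then $\phi_{\alpha,p}=0$ at double flats and $\sum_{\alpha\in\A_p}a_\alpha\phi_{\alpha,p}e_{\alpha,p}n_\alpha^T=0$ at multiple flats. Three pairwise non-proportional nilpotent $2\times2$ matrices are linearly independent. Therefore
\begin{equation}\label{four}
\text{for every $p$ the number of $\alpha\in\A_p$ with $\phi_{\alpha,p}\ne0$ is zero or at least four.}
\end{equation}

Suppose first that $N=3$, and regard the arrangement as a set of lines in $\R P^2$. Assume that the set $\mathcal B$ of lines with $v_\alpha\neq0$ is non-empty. A line of $\mathcal B$ contains at most one point $p$ with $\phi_{\alpha,p}=0$, namely $p=\R v_\alpha$. Every line contains at least three flats $p$, by the second formula in \eqref{sums} and the inequalities $\bar a_p<\kappa$. Hence by \eqref{four} the lines of $\mathcal B$ are not concurrent. Let $t_k$ be the number of $k$-fold points of $\mathcal B$. By \eqref{four} we have $2t_2+3t_3\le|\mathcal B|$. On the other hand, the de Bruijn--Erd\H os inequality $\sum t_k\ge|\mathcal B|$ and Melchior's inequality $t_2\ge3+\sum_{k\ge4}(k-3)t_k$ \cite{Me} give $|\mathcal B|\le 2t_2+t_3-3$. This contradiction shows that all $v_\alpha$ vanish.

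Now let $N>3$. Since diagrams are connected, for a multiple flat $p$ the subsystem $\A_p$ lies in an irreducible subsystem $\A_X$ of rank three. The previous paragraph used only \eqref{four}, so it applies to the vectors $P_Xv_\alpha$, $\alpha\in\A_X$. Thus all $\phi_{\alpha,p}$ vanish, and $v_\alpha=0$ by \eqref{sums}.

Finally, the collection $(I-P_\alpha)Yn_\alpha$ is admissible and has $S=\sum a_\alpha(I-P_\alpha)YP_\alpha$. The map $Y\mapsto S$ is a positive combination of orthogonal projections on $\operatorname{End}V$. Its kernel consists of the operators for which every $n_\alpha$ is an eigenvector, and these are scalar by irreducibility. So its image consists of all traceless operators. Since $\tr S=0$ for any admissible collection, the second claim follows from the first.
\end{proof}

Consider the system
\begin{equation}\label{system}
d\psi=t\,\Omega\psi,\qquad \Omega=\sum_{\alpha\in\A}a_\alpha P_\alpha\,d\log(\alpha,x),\qquad t\in\C,
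\end{equation}
for a $V_\C$-valued function on the complement $\mathcal M$ of the complexified arrangement. It is compatible because $[P_\alpha,M_p]=0$ for $\alpha\in\A_p$. Let $\rho_t$ be its monodromy representation. A statement holds for \emph{generic} $t$ if it holds outside a countable set.

\begin{theorem}\label{periodic}
Suppose that the weights are integers. Then $\rho_t$ is irreducible for generic $t$, and there is an even integer $T>0$ such that $\rho_{t+T}\cong\rho_t$ for generic $t$.
\end{theorem}
\begin{proof}
For a loop $\gamma_\alpha$ around $\Pi_\alpha$ we have $\rho_t(\gamma_\alpha)=I+2\pi it\,a_\alpha P_\alpha+O(t^2)$. The operators $P_\alpha$ generate $\operatorname{End}V$, so $\rho_t$ is irreducible outside a discrete set. Let $\mathcal R$ be the variety of pairs $(z,\rho)$, where $z\in\C^\times$ and $\rho\colon\pi_1(\mathcal M)\to GL_N(\C)$ is an irreducible representation such that each $\rho(\gamma_\alpha)-I$ has rank one and trace $z^{a_\alpha}-1$. Fix a small $t\ne0$. We claim that any tangent vector to $\mathcal R$ at $(e^{2\pi it},\rho_t)$ with $dz=0$ comes from conjugation.

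If all residues of a flat logarithmic connection of the form \eqref{system} are small, then its cohomology is computed by the logarithmic forms with constant coefficients \cite{ESV,STV}. We apply this to $H^1(\mathcal M,\operatorname{End}\rho_t)$. Up to conjugation, our tangent vector is then given by the monodromy of a flat connection over $\C[\epsilon]/(\epsilon^2)$ in which $a_\alpha P_\alpha$ is replaced with some $R_\alpha=a_\alpha P_\alpha+\epsilon B_\alpha$. The local monodromy is conjugate to $\exp(2\pi itR_\alpha)$, so the rank and trace conditions give
$$
R_\alpha=a_\alpha(n_\alpha+\epsilon v_\alpha)(n_\alpha+\epsilon v'_\alpha)^T,\qquad v_\alpha,v'_\alpha\in\Pi_\alpha\otimes\C .
$$
Flatness means that $R_\alpha$ commutes with $R_p=\sum_{\beta\in\A_p}R_\beta$ for $\alpha\in\A_p$. Hence for multiple $p$ the vectors $n_\alpha+\epsilon v_\alpha$ lie in the rank two spectral summand of $R_p$ which deforms $p^\perp$. Thus $(v_\alpha)$ is admissible, and by transposition so is $(v'_\alpha)$. Proposition \ref{rigid} applies to their real and imaginary parts, so after a conjugation all $v'_\alpha$ vanish. The operator $\sum R_\alpha=\kappa I+\epsilon S$ commutes with every $R_\alpha$, so the traceless operator $S$ is scalar and hence zero. Then all $v_\alpha$ vanish, which proves the claim.

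The arc $t\mapsto(e^{2\pi it},\rho_t)$ therefore lies in an irreducible component of $\mathcal R$ of dimension at most $N^2$. The group $PGL_N(\C)$ acts freely on this component, so any two invariant functions on it are algebraically dependent. Thus each entire function $\tr\rho_t(\gamma)$ is algebraic over $\C(e^{2\pi it})$. All its integer translates are roots of one polynomial, so two of them coincide. Finitely many traces separate irreducible representations, and we take a common even period $T$ of these traces.
\end{proof}

\section{Two-dimensional subsystems and metric trees}\label{s.trees}

In this Section and the next one the weights are integers. Let $\Omega_p$ be the part of $\Omega$ corresponding to $\A_p$, and consider a small complex ball orthogonal to $p$ at a generic point. For generic $t$ no two eigenvalues of $tM_p$ differ by a non-zero integer. Hence on this ball a holomorphic gauge transformation, equal to $I$ at the centre, reduces \eqref{system} to $d\psi=t\Omega_p\psi$. The solutions with values in $p^\perp_\C$ form the subspace spanned by the images of the operators $\rho_t(\gamma_\alpha)-I$, $\alpha\in\A_p$. So this rank two system also has $T$-periodic monodromy.

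\subsection{The tree of a multiple flat}
Let $|\A_p|=m\ge3$. Choose orthonormal coordinates $y_1,y_2$ in $p^\perp$ and put $y_\pm=y_1\pm iy_2$, $w=y_+/y_-$. Real lines correspond to points of the circle $|w|=1$, and the points $w_\alpha$ of the lines $\Pi_\alpha\cap p^\perp$ satisfy $\sum a_\alpha w_\alpha=0$. The substitution $\psi=\prod_{\alpha\in\A_p}(n_\alpha,y)^{ta_\alpha/2}\chi$ turns the rank two system into
\begin{equation}\label{ranktwo}
\frac{d\chi_+}{dw}=t\varphi_+\chi_-,\qquad \frac{d\chi_-}{dw}=t\varphi_-\chi_+,\qquad
\varphi_\pm=\frac12\sum_{\alpha\in\A_p}\frac{a_\alpha w_\alpha^{\pm1}}{w_\alpha-w}.
\end{equation}
The forms $\varphi_\pm dw$ are regular at infinity, so each has $m-2$ zeros. Reflection in the unit circle followed by complex conjugation interchanges these forms. Since $\re\varphi_+>0$ for $|w|\le1$, the zeros of $\varphi_+dw$ lie outside the closed unit disc and the zeros of $\varphi_-dw$ lie in the open disc. Put
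$$
d\zeta=2\sqrt{\varphi_+\varphi_-}\,dw .
$$
This form has residues $\pm a_\alpha$, and it is real and non-zero along the $m$ open arcs into which the points $w_\alpha$ divide the circle.

\begin{lemma}\label{tree}
The curves $\re d\zeta=0$ issuing from the zeros of $\varphi_-$ form a tree $\T_p$ in the closed unit disc with the following properties.

\textup{(1)} It has one leaf on each of the $m$ arcs. Its other vertices, called nodes, are the zeros of $\varphi_-$. A zero of order $k-2$ has valence $k$.

\textup{(2)} It cuts the disc into $m$ faces, one for each point $w_\alpha$. A branch of $\zeta$ maps the interior of this face conformally onto the half-strip $\re\zeta<0$, $0<\im\zeta<\pi a_\alpha$, and the vertical side corresponds to a path in $\T_p$.
\end{lemma}
\begin{proof}
By periodicity, for generic $t$ there is an invertible single-valued matrix function $U_t(y)$ on the complement of the lines in $p_\C^\perp$ such that
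\begin{equation}\label{shift}
dU_t=(t+T)\Omega_pU_t-tU_t\Omega_p .
\end{equation}
Near a generic point of $\Pi_\alpha$ it equals $(n_\alpha,y)^{Ta_\alpha P_\alpha}$ up to holomorphic invertible factors. So $U_t$ is a homogeneous polynomial of degree $T\kappa_p$. Scale it to have norm one and let $t\to\infty$ along a subsequence. The limit $U\ne0$ commutes with $\Omega_p$.

Away from the zeros and poles of $\varphi_\pm dw$ write $\Omega_p=\pi_1dr_1+\pi_2dr_2$, where $\pi_j$ are the eigenprojections and $dr_1-dr_2=d\zeta$. Then $U=u_1\pi_1+u_2\pi_2$. By \eqref{shift} we have $\tr(\pi_jdU_t)=T\tr(\pi_jU_t)\,dr_j$, and in the limit $du_j=Tu_j\,dr_j$. At a zero of $\varphi_\pm dw$ the traceless part of $\Omega_p$ is non-zero and nilpotent, so the eigenvalues of $U$ coincide there. The functions $r_j$ are bounded near such a point, and hence neither $u_j$ vanishes identically. Thus $u=u_1/u_2$ satisfies $d\log u=Td\zeta$, and $u=1$ at all zeros of $\varphi_\pm dw$.

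It follows that the rational function $J(w)=u+u^{-1}=(\tr U)^2/\det U-2$ has poles of order $Ta_\alpha$ at the points $w_\alpha$, has no other poles, and has no finite critical values other than $\pm2$. Therefore the complement of the graph $\Gamma=J^{-1}[-2,2]=\{|u|=1\}$ consists of $m$ discs, each containing one pole. For the branch with $|u|<1$, the function $u^{1/(Ta_\alpha)}$ identifies the disc containing $w_\alpha$ with the unit disc.

The function $\log|u|$ is determined up to sign by its differential and by its vanishing at the zeros. So $\Gamma$ is symmetric in the unit circle. It meets each arc exactly once, because $\log|u|$ is monotone and unbounded in both directions along the arc. This gives (2) for $\T_p=\Gamma\cap\{|w|\le1\}$, and the valences follow from the local form of $\zeta$. The graph $\T_p$ has no cycles, since a cycle would enclose a component without a pole. A forest with $m$ leaves and $\sum(k-2)=m-2$ is connected.
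\end{proof}

We measure lengths in $\T_p$ by $|d\zeta|/\pi$, so that the path along the face of $\alpha$ has length $a_\alpha$. A change of orientation of $p^\perp$ replaces $\T_p$ with its mirror image. A chamber $K$ whose walls $\Pi_i,\Pi_j$ contain $p$ determines an arc, and hence a leaf of $\T_p$. Define
\begin{equation}\label{Cij}
C_{ij}(q)=\sum_\nu b_\nu q^{x_\nu},\qquad b_\nu=2\cos\frac{\pi}{k_\nu}.
\end{equation}
Here $\nu$ runs over the nodes on the boundary of the face of $\Pi_i$, the number $k_\nu$ is the valence of $\nu$, and $x_\nu\in(0,a_i)$ is its distance from the leaf of $K$. If $\Pi_i\cap\Pi_j$ is double we put $C_{ij}=0$. Throughout, $q^x=e^{-\pi itx}$.

\subsection{Asymptotics of solutions}
Let $\Pi_i=\Pi_\alpha$ be a wall of $K$. The Frobenius method gives a solution of \eqref{system} on $K$ with the following expansion near the corresponding open facet:
$$
\psi_i=(n_i,x)^{ta_i}\big(h(x)^tn_i+O((n_i,x))\big),\qquad h(x)=\prod_{\beta\ne\alpha}|(n_\beta,x)|^{a_\beta(n_\alpha,n_\beta)^2}.
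$$
It is holomorphic in $t$ near $[0,\infty)$ and equals $n_i$ at $t=0$. For generic $t$ it spans the image of $\rho_t(\gamma_\alpha)-I$, where $\gamma_\alpha$ goes around this facet.

Continue the solutions $\psi_j$ to the chamber $K'$ on the other side of $\Pi_i$, along a small half-circle on which $\arg(n_i,x)$ increases from $0$ to $\pi$. By the reduction to $\Omega_p$, the solutions $\psi_j'$ attached to $K'$ satisfy
\begin{equation}\label{psicross}
\psi_i'=-q^{a_i}\psi_i,\qquad \psi_j'=\lambda_j(t)\psi_j+\mu_j(t)\psi_i\quad(j\neq i).
\end{equation}
The coefficients are meromorphic in $t$, and at $t=0$ they are those of \eqref{normals}. If $\Pi_i\cap\Pi_j$ is double then $\lambda_j=1$ and $\mu_j=0$. We call a function of $t$ \emph{elementary} if it has the form $\varepsilon e^{\eta t}$ with constants $|\varepsilon|=1$ and $\eta\in\R$.

\begin{lemma}\label{wkb}
Let $p=\Pi_i\cap\Pi_j$ be multiple. As $t\to+\infty$ through generic values, $\lambda_j(t)$ and $\mu_j(t)$ are equal, up to elementary factors, to $1+o(1)$ and $C_{ij}(q)+o(1)$ respectively.
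\end{lemma}
\begin{proof}
Orient $p^\perp$ so that the half-circle lies in $|w|\le1$. Put $Q=\varphi_-/\varphi_+$ and $ds=\varphi_+dw$. Then \eqref{ranktwo} becomes $d^2\chi_+/ds^2=t^2Q\chi_+$, and $Y=Q^{1/4}\chi_+$ satisfies
$$
\frac{d^2Y}{d\zeta^2}=\Big(\frac{t^2}4+W\Big)Y,\qquad W=Q^{-1/4}\frac{d^2Q^{1/4}}{d\zeta^2}.
$$
Let $F$ be the face of $\Pi_i$, with $\zeta$ as in Lemma \ref{tree}. The leaf of $K$ is at $\zeta=0$ and the nodes are at $\zeta_\nu=\pi ix_\nu$. Let $F_0,\dots,F_r$ be the faces on the other side of the consecutive edges of $F$, so that $F_0$ and $F_r$ are the faces of $\Pi_j$ and $\Pi_j'$. Continue $\zeta$ and $Q^{1/4}$ across these edges. Define solutions $\chi$ and $\chi^l$, $0\le l\le r$, by
\begin{equation}\label{recessive}
\chi_+\sim Q^{-1/4}e^{t\zeta/2},\qquad \chi^l_+\sim Q^{-1/4}e^{-t\zeta/2}
\end{equation}
at the poles of $F$ and $F_l$ respectively. Each of them is recessive at its pole.

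Up to elementary factors, the solutions $\chi,\chi^0,\chi^r$ correspond to $\psi_i,\psi_j,\psi_j'$. Indeed, $|Q|=1$ on the unit circle and $\zeta$ is real on the arc of $K$. On the arc of $K'$ the phase $e^{-\pi ita_i/2}$ of $e^{-t\zeta/2}$ cancels the phase of $\prod(n_\alpha,y)^{ta_\alpha/2}$.

Let $\nu$ be the node common to $F_{l-1}$, $F$ and $F_l$, and let $k$ be its valence. In each of these faces consider the horizontal ray from $\zeta_\nu$ to the pole. The function $W$ decays exponentially at the pole, and so $|W|\le\mathrm{const}\,|\zeta-\zeta_\nu|^{-2}$ on the whole ray. By the Liouville--Green estimate \cite[Chapter 6]{Ol}, the relative error in \eqref{recessive} on the ray is $O(1/(t|\zeta-\zeta_\nu|))$ for $t|\zeta-\zeta_\nu|\ge1$.

Put $\xi=\mathrm{const}\cdot t^{2/k}(s-s_\nu)$, with the constant chosen so that the equation tends to $y''=\xi^{k-2}y$ and the ray in $F$ tends to the positive axis. Let $y_0$ be the solution of the limit equation with $y_0\sim\xi^{(2-k)/4}\exp(-\frac2k\xi^{k/2})$ as $\xi\to+\infty$. Put $y_{\pm1}(\xi)=e^{\pm\pi i/k}y_0(e^{\mp2\pi i/k}\xi)$. Comparison of the initial data at $\xi=0$ gives the classical relation (cf. \cite{Si})
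$$
y_1+y_{-1}=2\cos(\pi/k)\,y_0 .
$$
Also $y_{\pm1}\sim\pm i\,\xi^{(2-k)/4}\exp(\frac2k\xi^{k/2})$ along the rays $\arg\xi=\pm2\pi/k$.

After multiplication by a common factor, the solutions $e^{-t\zeta_\nu/2}\chi_+$, $e^{t\zeta_\nu/2}\chi_+^{l-1}$, $e^{t\zeta_\nu/2}\chi_+^l$ are bounded on segments of their rays in the $\xi$-plane, so they form precompact families. The error estimate identifies their limits as $y_0$ and the two functions $\mp iy_{\pm1}$. Hence
$$
\chi^l=(1+o(1))\chi^{l-1}+\big(\pm i\,b_\nu q^{x_\nu}+o(1)\big)\chi .
$$
The sign is the same for all $l$, since $F$ stays on the same side of the path. Combining these relations for $l=1,\dots,r$ proves the lemma.
\end{proof}

\section{Wall-crossing formulas}\label{s.wall}

Periodicity turns the asymptotics of Lemma \ref{wkb} into exact formulas.

\begin{theorem}\label{wall}
The solutions $\psi_i$ attached to all chambers can be multiplied by meromorphic functions of $t$, regular and positive at $t=0$, so that the resulting solutions $f_i$ satisfy
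\begin{equation}\label{cross}
f_i'=-q^{a_i}f_i,\qquad f_j'=f_j+C_{ij}(q)f_i\quad(j\ne i)
\end{equation}
for every crossing of a wall $\Pi_i$.
\end{theorem}
\begin{proof}
Consider the graph whose vertices are the pairs formed by a chamber and one of its walls, with an oriented edge for each non-zero coefficient in each relation \eqref{psicross}. For a closed path in this graph let $Z(t)$ be the product of these coefficients, taken with exponents $\pm1$ according to the orientation. Let $Z^0(t)$ be the same product for \eqref{cross}.

The product $Z$ does not change when the solutions $\psi_i$ are rescaled. So for generic $t$ it depends only on the isomorphism class of $\rho_t$, and $Z(t+T)=Z(t)$. Fix a generic $t>0$. By Dirichlet's approximation theorem there is a sequence $t_l\to+\infty$ in $t+T\Z$ along which the finitely many powers $q^x$ in \eqref{cross} tend to their values at $t$. Lemma \ref{wkb} gives
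$$
Z(t)=Z(t_l)=\varepsilon e^{\eta t_l}\big(Z^0(t)+o(1)\big),\qquad|\varepsilon|=1,\quad\eta\in\R .
$$
Hence $\eta=0$ and $Z=\varepsilon Z^0$ identically. At $t=0$ the ratios of the corresponding coefficients in \eqref{psicross} and \eqref{cross} are positive, so $\varepsilon=1$. Thus these ratios have product one along every closed path, and they can be removed by a rescaling of the required kind.
\end{proof}

Put $[x]=q^{-x}-q^x$ and, in the notation of \eqref{Cij},
\begin{equation}\label{Aij}
A_{ij}=\sum_\nu b_\nu\frac{[a_i-x_\nu]}{[a_i]}=\sum_\nu b_\nu\frac{q^{x_\nu}-q^{2a_i-x_\nu}}{1-q^{2a_i}}\qquad(i\ne j).
\end{equation}
Let $\mathbb F$ be the field of fractions of the ring of finite real linear combinations of the powers $q^x$, $x\in\R$, with the involution $q\mapsto q^{-1}$. We expand elements of $\mathbb F$ in increasing powers of $q$. The following properties of a non-zero series $A_{ij}$ are clear from \eqref{Aij}.
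\begin{enumerate}
\item[(A1)] Its lowest coefficient is positive. All its coefficients are of the form $0$ or $\pm b_\nu$, so their absolute values are less than $2$.
\item[(A2)] The sum of its terms with exponents less than $a_i$ is $C_{ij}$. The weight $a_i$ is the mean of the exponents of the first negative term and of the term preceding it.
\item[(A3)] The series $A_{ij}$ and $A_{ji}$ have the same lowest term, which comes from the node next to the leaf of $K$.
\end{enumerate}

\begin{lemma}\label{gram}
There is a non-degenerate sesquilinear form over $\mathbb F$ which is compatible with all relations \eqref{cross}. In each chamber its Gram matrix $G_{ij}=G(f_i,f_j)$ satisfies
\begin{equation}\label{GA}
G_{ij}=G_{ji}=-A_{ij}G_{ii}\qquad(i\ne j).
\end{equation}
All the entries $G_{ii}$ of all chambers have the same lowest term. Moreover, at $t=0$ we have $A_{ij}=-(f_i,f_j)/(f_i,f_i)$.
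\end{lemma}
\begin{proof}
Wall crossings generate the fundamental groupoid of $\mathcal M$ \cite{Sa}. So \eqref{cross} defines an absolutely irreducible representation $\rho$ over $\mathbb F$ whose character is that of $\rho_t$. Since $\Omega$ is symmetric, $\rho_{-t}$ is dual to $\rho_t$. Thus the conjugate of $\rho$ by the involution and the dual of $\rho$ have the same character. They are therefore isomorphic, which gives the form $G$.

When $\Pi_i$ is crossed back from $K'$ to $K$, the distances $x_\nu$ are replaced with $a_i-x_\nu$. The two crossings form a loop around $\Pi_i$, and their composition is
$$
f_i\mapsto q^{2a_i}f_i,\qquad f_j\mapsto f_j+(1-q^{2a_i})A_{ij}f_i .
$$
The fixed vectors $f_j+A_{ij}f_i$ are orthogonal to $f_i$ on both sides. This proves \eqref{GA} and shows that $G_{ii}\neq0$. The claim about lowest terms follows from (A3), the connectedness of the diagrams and the equality $G'_{ii}=G_{ii}$. Finally, as $t\to0$ the fixed hyperplane of the monodromy around $\Pi_i$ tends to $n_i^\perp$, which gives the last claim.
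\end{proof}

A common rescaling of the weights replaces $q$ with a power of $q$. So the series $A_{ij}$ are defined whenever the weights are commensurable.

\begin{lemma}\label{unique}
A system with commensurable weights is determined by the weights $a_i$ and the series $A_{ij}$ of one of its chambers.
\end{lemma}
\begin{proof}
These data determine $G$ up to a factor by \eqref{GA}, and they determine $C_{ij}$ by (A2). So they determine the matrix $G'$ and the series $A'_{jk}$ of any adjacent chamber, and then its weights by (A2). At $t=0$ they determine the vectors $f_i$ up to an orthogonal map and a common factor. The normals to the walls of all other chambers are then given by \eqref{cross}.
\end{proof}

We call a chamber \emph{integral} if there are $\varepsilon_1,\dots,\varepsilon_N\in\{0,1\}$ such that the coefficients of $A_{ij}$ lie in $\Z$ when $\varepsilon_i=\varepsilon_j$ and in $\sqrt2\,\Z$ when $\varepsilon_i\ne\varepsilon_j$.

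\begin{lemma}\label{integral}
A chamber adjacent to an integral chamber is integral, with the same numbers $\varepsilon_i$. If an integral chamber exists then the arrangement is crystallographic.
\end{lemma}
\begin{proof}
The matrices of series which satisfy the above condition on the coefficients form a ring $\Lambda$. Normalize $G$ by $G_{11}=1$. If $i$ and $j$ are joined, then the common lowest coefficient of $A_{ij}$ and $A_{ji}$ is $1$ or $\sqrt2$. So $G_{jj}/G_{ii}=A_{ij}/A_{ji}$ has integer coefficients, and $G\in\Lambda$. By (A2) the matrix of \eqref{cross} and its conjugate transpose lie in $\Lambda$. Hence $G'\in\Lambda$. The diagonal entries of $G'$ have lowest term $1$, so their inverses have integer coefficients. Thus $K'$ is integral by \eqref{GA}.

At $t=0$ the bases $(2^{\varepsilon_i/2}f_i)$ of adjacent chambers are related by integer matrices of determinant $-1$. So they all span the same lattice.
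\end{proof}

The same proof applies to a single pair of walls through a multiple flat $p$, as long as only hyperplanes containing $p$ are crossed.

\section{The crystallographic property}\label{s.cryst}

We put $\tau=2\cos(\pi/5)$, so that $\tau^2=\tau+1$. A flat $p$ is called \emph{pentagonal} if it lies in exactly five hyperplanes, and these have equal weights and form equal angles. An arrangement with such a flat is not crystallographic, since it has an irrational cross-ratio.

\subsection{Rank three}

\begin{proposition}\label{rankthree}
Let $N=3$ and let the weights be commensurable. Then either all chambers are integral, or $\A$ is equivalent to $H_3$ or $(H_4,A_1)$.
\end{proposition}
\begin{proof}
Let $m_1,m_2,m_3$ be the numbers of planes through the three edges of a chamber. By Euler's formula the sum of $m_1^{-1}+m_2^{-1}+m_3^{-1}-1$ over all chambers equals $4$. In each chamber at most one $m_i$ equals $2$. So there is a chamber $K$ for which $\Pi_1\cap\Pi_3$ is double, $\Pi_2\cap\Pi_3$ is triple, and $p=\Pi_1\cap\Pi_2$ lies in three, four or five planes.

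The tree of a triple flat has one node, of valence three. If all nodes of $\T_p$ have valence three, or if $\T_p$ has a single node of valence four, then $K$ is integral and Lemma \ref{integral} applies.

Suppose that $\T_p$ has two nodes, of valences four and three. The first node carries three leaves. For a chamber at the middle leaf, both series of the pair of walls through $p$ have coefficients in $\sqrt2\,\Z$. By the remark after Lemma \ref{integral} the same holds for all chambers around $p$. This is impossible, since the second node has $b_\nu=1$.

It remains to consider a single node of valence five. We do this in three steps.

\emph{Step 1: the five edges of $\T_p$ have equal lengths.} Going around $p$, let $\ell_j$ be the length of the edge of the $j$-th chamber, and let $-g_j$ be the off-diagonal Gram entry of its two walls through $p$. The wall between the chambers $j-1$ and $j$ has weight $\ell_{j-1}+\ell_j$. Let $G_j$ be its diagonal entry. By \eqref{GA},
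$$
g_j[\ell_j]=\tau G_j\frac{[\ell_{j-1}][\ell_j]}{[\ell_{j-1}+\ell_j]}=g_{j-1}[\ell_{j-1}].
$$
Scale $G$ so that this common value is $2\tau$, and put $h_j=(1+q^{2\ell_j})/(1-q^{2\ell_j})$. Then $G_j=h_{j-1}+h_j$ and $g_j^2=\tau^2(h_j^2-1)$. The determinant $G_jG_{j+1}-g_j^2$ is preserved by \eqref{cross}. Equating its values for $j-1$ and $j$ gives
$$
h_{j+1}-h_{j-2}=\tau(h_j-h_{j-1}).
$$
The series $h_j$ have integer coefficients, so they are all equal.

We now scale the weights so that $\ell_j=1$, and we scale $G$ so that all $G_j=1$. The planes through $p$ have weight $2$. The tree of $\Pi_2\cap\Pi_3$ has edges of lengths $x$, $2-x$ and $z$, where $x$ corresponds to $K$ and $a_3=x+z$. Thus $A_{13}=A_{31}=0$ and
\begin{equation}\label{data}
A_{12}=A_{21}=\tau\frac{[1]}{[2]},\qquad A_{23}=\frac{[2-x]}{[2]},\qquad A_{32}=\frac{[z]}{[x+z]} .
\end{equation}

\emph{Step 2: $x=1$.} Consider a wall with $a_i=2$, $G_{ii}=1$, $C_{ij}=bq^y$ and $C_{ik}=b'q^{y'}$, where $j\neq k$. By \eqref{cross} and \eqref{GA}, crossing this wall gives
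$$
G'_{jk}=G_{jk}-bb'\frac{[2-y-y']}{[2]} .
$$
After crossing $\Pi_2$ we therefore have $A'_{13}=\tau[1-x]/[2]$, and also $A'_{23}=[x]/[2]$. So $x\le1$ by (A1). If $x<1$ then $C'_{13}=\tau q^{1+x}$ and $C'_{12}=\tau q$. Crossing $\Pi_1'$ then gives $A''_{23}=(1-\tau^2)[x]/[2]$, which contradicts (A1).

\emph{Step 3: $z\in\{1,2\}$.} Cross the wall $\Pi_3$ of $K$. Then $a_2'=1+z$ and $A'_{23}=A'_{32}$, so
$$
G'_{11}=1,\qquad G'_{12}=-\tau\frac{[1]}{[2]},\qquad G'_{22}=G_{33}=\frac{[1][1+z]}{[2][z]} .
$$
Hence $A'_{21}=\tau[z]/[1+z]$ and $C'_{21}=\tau q$. Now cross $\Pi_2'$. We get $G''_{11}=1-\tau^2+\tau^2G'_{22}$ and $G''_{12}=-\tau[1]^2/([2][z])$, so
$$
A''_{12}=\frac{\tau[1]}{[z+1]-\tau[z-1]}=\frac{\tau q^z(1-q^2)}{1-\tau q^2+\tau q^{2z}-q^{2z+2}} .
$$
If $z$ is not an integer then the coefficient of $q^{3z}$ is $-\tau^2$, which contradicts (A1). By Lemma \ref{gram} the Gram determinant of $n_1,n_2,n_3$ is $1-\tau^2/4-z/(2z+2)$. It is negative for $z\ge3$, so $z\in\{1,2\}$.

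By \eqref{data} and Lemma \ref{unique}, there are at most two inequivalent systems with a non-integral chamber. The systems $H_3$ and $(H_4,A_1)$ are inequivalent, have commensurable weights and have pentagonal flats. So they are these two systems.
\end{proof}

\subsection{Higher rank}
Normalize $H_3$ and $H_4$ so that the weights equal $2$. Then $\kappa=10$ for $H_3$, and $\kappa=30$ for $H_4$ and $(H_4,A_1)$. The pentagonal flats of $(H_4,A_1)$ come from the subsystems $I_2(5)\times A_1$, so the planes through them also have weight $2$. A chamber of $(H_4,A_1)$ at such a flat is a facet of a Coxeter chamber, lying in the wall orthogonal to the two walls of $I_2(5)$. Thus if $\Pi_1\cap\Pi_2$ is pentagonal then, up to interchanging $1$ and $2$,
\begin{equation}\label{Hangles}
(n_1,n_3)=0,\qquad (n_2,n_3)^2=\begin{cases}1/4&\text{for }H_3,\\ 1/3&\text{for }(H_4,A_1).\end{cases}
\end{equation}

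\begin{lemma}\label{Hfour}
If $N\ge4$, the weights are commensurable and there is a pentagonal flat, then $\A$ is equivalent to $H_4$.
\end{lemma}
\begin{proof}
Take a chamber $K$ with $\Pi_1\cap\Pi_2$ pentagonal, and normalize $a_1=a_2=2$. By Proposition \ref{rankthree}, formula \eqref{Hangles} applies to any wall joined to $1$ or $2$. Suppose there were two such walls. Then the Gram matrix of the four normals would be entrywise at most the Gram matrix of a Coxeter diagram formed by an edge labelled $5$ and two further edges attached to it. Neither of the two such diagrams is positive definite. Since the off-diagonal entries are non-positive, our Gram matrix would not be positive definite either. So there is exactly one such wall, say $\Pi_3$, and we may assume that it is joined to $\Pi_2$.

Restrict $\A$ to $\Pi_4\cap\dots\cap\Pi_N$. The face of $K$ in this flat is a chamber of the restriction, with normals $n_1$, $n_2$ and the projection $\bar n_3$ of $n_3$. Its diagram is connected. The subsystem spanned by $n_1,n_2,n_4,\dots,n_N$ splits off $I_2(5)$ orthogonally, so the restriction has a pentagonal flat with weights $2$. By Proposition \ref{rankthree} we get $\kappa\in\{10,30\}$. The same holds for the constant $\kappa_X<\kappa$ of the subsystem spanned by $n_1,n_2,n_3$. Thus this subsystem is $H_3$, the restriction is $(H_4,A_1)$, and $\kappa=30$.

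If $N\ge5$, the same argument applies to an irreducible subsystem of rank four containing $\A_X$. Its constant is then $30$, which contradicts Lemma \ref{kappa}. So $N=4$. By \eqref{Hangles} we have $|\bar n_3|^2=3/4$, and hence $(n_3,n_4)=-1/2$. Thus $K$ is a Coxeter chamber of type $H_4$.

The argument applies with the same numbering to each adjacent chamber. For the walls $\Pi_1,\Pi_2,\Pi_3$ this is because $\A_X=H_3$. For $\Pi_4$ it follows from \eqref{normals}, since $n_1$ and $n_2$ do not change and $(n_2,n_3')<0$. By induction, adjacent chambers are mirror images of each other, and the first wall of every chamber has weight $2$. All mirrors of $H_4$ are conjugate, so all weights are equal.
\end{proof}

\begin{lemma}\label{nopent}
If $N\ge4$, the weights are commensurable and there is no pentagonal flat, then all chambers are integral.
\end{lemma}
\begin{proof}
By Proposition \ref{rankthree}, all chambers of all irreducible subsystems of rank three are integral. Call an edge of a diagram odd if its series $A_{ij}$ has coefficients in $\sqrt2\,\Z$. It is sufficient to show that every cycle contains an even number of odd edges.

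Suppose not, and choose a shortest cycle violating this property among the diagrams of all chambers. It has no chords and its length $l$ is at least four. Number its vertices $1,\dots,l$ cyclically, and cross one of these walls, $\Pi_i$. By \eqref{normals} the edges of the cycle persist, and the only possible chord joins $i-1$ and $i+1$. The parities of the edges persist by Lemma \ref{integral} for subsystems of rank three. A chord would give a shorter cycle violating the property. So the new chamber has the same cycle without chords.

Now cross the walls $1,2,\dots,l,1,2,\dots$ in turn. Fix a point $x$ of the initial chamber and follow the numbers $y_j=(f_j,x)$, $1\le j\le l$, at $t=0$, as in the numbers game for Coxeter groups. Crossing $\Pi_i$ changes the sign of $y_i$ and adds $C_{i,i\pm1}(1)y_i$ to $y_{i\pm1}$, where $C_{i,i\pm1}(1)\ge1$. By induction, after crossing $\Pi_i$ all $y_j$ with $j\ne i$ are positive and $y_{i+1}>|y_i|$. So each step increases the number of hyperplanes separating the chamber from $x$. This is impossible for a finite arrangement.
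\end{proof}

We can now drop the assumption on the weights.

\begin{theorem}\label{cryst}
Let $\A$ be an irreducible real $\vee$-system of rank at least three. Then either its arrangement is crystallographic, or $\A$ is equivalent to $H_3$, $H_4$ or $(H_4,A_1)$.
\end{theorem}
\begin{proof}
Suppose that the arrangement is not crystallographic, and consider the polytope of Proposition \ref{known}(3). By Proposition \ref{rankthree} and Lemmas \ref{integral}, \ref{Hfour}, \ref{nopent}, each rational point of its relative interior corresponds to one of the three listed systems. So there are only finitely many such points. They are dense, and hence the polytope is a single point.
\end{proof}

\section{The list of real $\vee$-systems}\label{s.list}

In this Section we describe a system by covectors $\alpha$ with multiplicities $c_\alpha$. It consists of the covectors $\sqrt{c_\alpha}\,\alpha$, and the inner product is given by the form $\sum c_\alpha\alpha\otimes\alpha$. Consider the following families, where multiplicities are shown in angle brackets:
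\begin{align*}
A_N(c)\colon\ & e_i-e_j\ \langle c_ic_j\rangle,\quad 0\le i<j\le N;\\
B_N(\gamma;c)\colon\ & e_i\pm e_j\ \langle c_ic_j\rangle,\quad e_i\ \langle 2c_i(c_i+\gamma)\rangle;\\
F_4(s)\colon\ & \text{long roots of }F_4\ \langle1\rangle,\quad \text{short roots}\ \langle s\rangle;\\
AB_4(s)\colon\ & \tfrac12(e_1\pm e_2\pm e_3\pm e_4)\ \langle1\rangle,\quad e_4\ \langle\tfrac{3-s}{2s}\rangle,\\
& e_i\ \langle\tfrac{s+1}2\rangle,\quad e_i\pm e_j\ \langle\tfrac{s-1}4\rangle,\quad i,j\le3;\\
D_3(r,s)\colon\ & e_1\pm e_2\pm e_3\ \langle1\rangle,\quad e_1\ \langle2(r+s-1)\rangle,\\
& e_2\ \langle\tfrac{2(s-r+1)}r\rangle,\quad e_3\ \langle\tfrac{2(r-s+1)}s\rangle;\\
G_3(s)\colon\ & e_1,\ e_2,\ e_1+e_2\ \langle2s+1\rangle,\quad e_1-e_2,\ 2e_1+e_2,\ e_1+2e_2\ \langle\tfrac{2s-1}3\rangle,\\
& e_1\pm e_3,\ e_2\pm e_3,\ e_1+e_2\pm e_3\ \langle1\rangle,\quad e_3\ \langle\tfrac3s\rangle;\\
W_4(s)\colon\ & \xi_i+\eta_j\ \langle1\rangle,\quad \xi_i-\xi_j\ \langle\tfrac{1-s}{1+s}\rangle,\quad \eta_i-\eta_j\ \langle\tfrac{s}{2-s}\rangle,\quad i,j\le3.
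\end{align*}
Covectors are taken up to sign, and in the last family $\sum\xi_i=\sum\eta_i=0$. The first six families are known \cite{CV,FV07,FV08}. The three-dimensional restrictions of $F_4(s)$ and $AB_4(s)$ form the families $F_3(s)$ and $(AB_4(s),A_1)_{1,2}$. In each family, including the restricted ones, the parameters take the values for which its multiplicities are non-negative. Covectors of multiplicity zero are omitted.

We need the following results.

\begin{proposition}\label{cited}
\textup{(1)} Every irreducible crystallographic arrangement of rank three occurs in Gr\"unbaum's catalogue \cite{Gr} of simplicial arrangements. In rank at least four every such arrangement is a restriction of a Weyl arrangement \cite{Cu,CH12,CH15,CL}.

\textup{(2)} The irreducible $\vee$-systems on the arrangements of this catalogue are those listed in \cite{SV} \textup{(see \cite{BPV})}. They are the members of the three-dimensional families above, the systems $H_3$ and $(H_4,A_1)$, and the systems
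\begin{equation}\label{six}
(E_7,A_1^2A_2),\ (E_8,A_1A_4),\ (E_8,A_2A_3),\ (E_8,A_1^2A_3),\ (E_8,A_1A_2^2),\ (E_8,A_1^3A_2).
\end{equation}

\textup{(3)} The systems \eqref{six} have no non-trivial deformations \cite[Theorem 6]{SV}.
\end{proposition}

It remains to find all $\vee$-systems on the Weyl restrictions of rank $N\ge4$. We call an arrangement \emph{rigid} if its polytope in Proposition \ref{known}(3) is a point. Thus the arrangements \eqref{six} are rigid.

The three projections $P_\alpha$ at a triple flat are linearly independent. So the inner product determines the ratios of the three multiplicities. In particular, if $|\alpha|=|\beta|$, then the $\vee$-condition for the triple $\alpha,\beta,\alpha-\beta$ is
\begin{equation}\label{triple}
c_\alpha=c_\beta,\qquad c_{\alpha-\beta}|\alpha-\beta|^2=2c_\alpha(\alpha,\beta).
\end{equation}

\begin{lemma}\label{families}
For $N\geq 4$ the $\vee$-systems on the restrictions of the classical Weyl arrangements are $A_N(c)$ and $B_N(\gamma;c)$. The $\vee$-systems on the arrangements $F_4$, $(E_7,A_3)$, $(E_6,A_1^2)$ and $(E_6,A_2)$ are respectively $F_4(s)$, $AB_4(s)$ with $1<s<3$, $AB_4(3)$, and $W_4(s)$ with $0<s<1$.
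\end{lemma}
\begin{proof}
In type $A_N$, orthogonality at the double flats shows that the positive number $(e_i-e_j,e_i-e_k)$, where $i,j,k$ are distinct, depends only on $i$. Denote it by $c_i^{-1}$. The inner product is then that of $A_N(c)$, and the triple flats determine the multiplicities.

The other classical restrictions consist of all the covectors $e_i\pm e_j$ and some of the $e_i$. The double flats $\{e_i\pm e_j,e_k\pm e_l\}$ show that the $e_i$ are orthogonal. Put $|e_i|^2=c_i^{-1}$. The triple flats force the multiplicities of $e_i\pm e_j$ to be $c_ic_j$, up to a common factor. Lemma \ref{kappa} then gives the multiplicities $2c_i(c_i+\gamma)$ for $e_i$.

The arrangements $(E_7,A_3)$ and $(E_6,A_1^2)$ are those of $AB_4(s)$ with and without $e_4$ \cite[proof of Theorem 2]{FV18}. In these two arrangements and in $F_4$, each covector $e_i\pm e_j$ forms double flats with the four covectors $e_i\mp e_j+\sigma e_k+\sigma'e_l$, where $\sigma,\sigma'=\pm1$. Hence $e_1,\dots,e_4$ are orthogonal, and we may assume that $|e_1|^2=|e_2|^2=|e_3|^2=1$ and $|e_4|^2=s$. For $F_4$ we also get $s=1$, and \eqref{triple} makes the multiplicities constant on each of the two orbits of roots. In the other two cases \eqref{triple} gives the multiplicities of $AB_4(s)$. For $(E_6,A_1^2)$ the covectors $e_1+e_2+e_3\pm e_4$ form a double flat, so $s=3$.

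The decomposition of $E_6$ with respect to $A_2^3$ shows that $(E_6,A_2)$ consists of the 15 covectors of $W_4(s)$. There are 27 double flats,
$$
\{\xi_i-\xi_j,\eta_k-\eta_l\},\qquad\{\xi_i-\xi_j,\xi_k+\eta_l\},\qquad\{\eta_i-\eta_j,\xi_l+\eta_k\},
$$
where $k\ne i,j$ in the last two types. The remaining pairs lie in 26 triple flats. These are the two subsystems $A_2$, the six triples $\{\xi_i+\eta_{\sigma(i)}\}$ for permutations $\sigma$, and the triples
$$
\{\xi_i+\eta_l,\ \xi_j+\eta_l,\ \xi_i-\xi_j\},\qquad\{\xi_l+\eta_i,\ \xi_l+\eta_j,\ \eta_i-\eta_j\}.
$$
Orthogonality at the double flats means that the $\xi_i$ and the $\eta_i$ form equilateral triples in orthogonal planes. We normalize $3|\xi_i|^2=1+s$ and $3|\eta_i|^2=2-s$. By \eqref{triple}, the conditions at all triple flats then hold exactly for the multiplicities of $W_4(s)$. These are positive for $0<s<1$.
\end{proof}

The Coxeter restriction $(E_6,A_2)$ itself is $W_4(1/2)$.

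\begin{lemma}\label{Erigid}
All other restrictions of rank $N\ge4$ of the arrangements $E_6,E_7,E_8$ are rigid.
\end{lemma}
\begin{proof}
We first show that an arrangement is rigid if it has the following two properties:
\begin{enumerate}
\item[(a)] its restrictions to three of its hyperplanes are rigid;
\item[(b)] some chamber has only double and triple faces of codimension two.
\end{enumerate}
Take two $\vee$-systems with commensurable weights on such an arrangement. By (a), their forms $\sum c_\alpha\alpha\otimes\alpha$ are proportional on each of the three hyperplanes, and the factors agree on the intersections. A quadratic form vanishing on three hyperplanes is zero, so the inner products are proportional. By (b), after a rescaling the two systems have the same weights at all faces of codimension two of the chamber. The tree of a triple flat is determined by its three weights. So the systems coincide by Lemma \ref{unique}, and rigidity follows from the density of rational points.

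Number the simple roots $\alpha_i$ as in Bourbaki, so that $2,3,4,5$ form the subdiagram $D_4$. The restrictions $(E_8,D_4)$ and $(E_7,\{2,5,7\})$ have the arrangement $F_4$. Up to conjugacy, the subsystems $L$ not covered by Lemma \ref{families} are those in the following table.
\begin{center}
\begin{tabular}{lll}
\hline
 & $L$ & three roots\\
\hline
$E_6$ & $\{1\}$, $\emptyset$ & $\alpha_2,\alpha_4,\alpha_5$\\
$E_7$ & $\{1,6,7\}$ & $\alpha_2,\alpha_4,\alpha_2+\alpha_4$\\
 & $\{1,2,6\}$, $\{1,6\}$ & $\alpha_3,\alpha_5,\alpha_7$\\
 & $\{6,7\}$, $\{7\}$, $\emptyset$ & $\alpha_1,\alpha_2,\alpha_3$\\
$E_8$ & $\{5,6,7,8\}$ & $\alpha_1,\alpha_2,\alpha_3$\\
 & $\{1,6,7,8\}$, $\{1,3,7,8\}$, $\{1,2,7,8\}$, & any three simple\\
 & $\{1,2,6,8\}$ and their subsets & roots outside $L$\\
\hline
\end{tabular}
\end{center}
Each $L$ contains at most one of the vertices $2,3,4,5$. So adding two vertices produces only components of type $A$, and the face of the fundamental chamber satisfies (b). Adding to $L$ any one of the three indicated roots gives, up to conjugacy, another entry of the table, the system $(E_6,A_1^2)$, or one of the systems \eqref{six}. So (a) holds by induction on $N$.
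\end{proof}

Theorem \ref{cryst}, Proposition \ref{cited} and Lemmas \ref{families}, \ref{Erigid} together give the classification.

\begin{theorem}\label{main}
Every irreducible real $\vee$-system of rank $N\ge3$ is equivalent to one of the following:
\begin{enumerate}
\item a member of the family $A_N(c)$ or $B_N(\gamma;c)$;
\item a member of one of the four-dimensional families $F_4(s)$, $AB_4(s)$, $W_4(s)$;
\item a member of one of the three-dimensional families $D_3(r,s)$, $F_3(s)$, $G_3(s)$, $(AB_4(s),A_1)_1$, $(AB_4(s),A_1)_2$;
\item a Coxeter system of type $E_6$, $E_7$, $E_8$, $H_3$, $H_4$, or a restriction of such a system.
\end{enumerate}
\end{theorem}

By \cite[Corollary 1.3]{BPV}, irreducible real $\vee$-systems are in bijection with real polyhedral K\"ahler arrangements. So Theorem \ref{main} also classifies the latter, together with their weights. For the underlying hyperplanes the answer has a uniform description.

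\begin{corollary}
An irreducible real arrangement of rank at least three is the arrangement of a real $\vee$-system if and only if it is linearly isomorphic to a Coxeter arrangement or to a restriction of one. The arrangement of any real $\vee$-system is hereditarily free.
\end{corollary}
\begin{proof}
Restrictions of Coxeter systems are $\vee$-systems \cite{FV07}. Conversely, the arrangement of $W_4(s)$ is $(E_6,A_2)$, or $D_4$ at the endpoints $s=0,1$. The other systems of Theorem \ref{main} have Coxeter restrictions as their arrangements by \cite[proof of Theorem 2]{FV18}. Coxeter arrangements are hereditarily free \cite{OT}. The same is true for arrangements of rank at most two, and the property is preserved under products.
\end{proof}

\end{document}
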